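# Failure of Fourier's Law for Stretched Anharmonic Chains Between Two Heat Baths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a chain of $N+1$ particles in $\mathbb R^d$, $d\ge2$, joined by central anharmonic springs, held under tension, and coupled to heat baths at its two ends. The bulk dynamics is Hamiltonian. We prove that the heat conductivity measured on the time scale $t$ is at least $c\min\{t,N^2/t\}^{1/3}$ for $1\le t\le N^2$, at every temperature and without any smallness or ergodicity assumption. For steady states at arbitrary bath temperatures, we show that a profile of bounded variation and fluctuations of central limit size force a heat current of at least $c(N\log N)^{-2/3}$. These two features of a normal conductor are therefore incompatible with Fourier's law. The proofs rest on an exact identity, due to rotation invariance, which shows that transverse sound of wavelength $n$ survives for a time of order $n^{3/2}$.

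## 1. Introduction

Eckmann and Hairer [EH03] developed global hypoelliptic estimates in order to study a Hamiltonian chain of anharmonic oscillators between two heat baths. They showed that its generator has compact resolvent and confined the spectrum to a cusp. Together with [EPR99a, EPR99b, RT02, Ca07, CEHR18], this gives a detailed picture of a chain of fixed length. The question behind these works, however, is how the heat current depends on the length $N$ [BLR00]. Fourier's law predicts the order $1/N$, and compactness arguments say nothing about it.

For chains that conserve momentum, Fourier's law is expected to fail. Simulations and fluctuating hydrodynamics indicate that the conductivity diverges like a power, typically $N^{1/3}$; see [LLP97, NR02, Sp14] and the review [LLP26]. Chains with transverse motion were studied by these methods in [WL04] and, for the model considered here, in [BCM19]. Proofs are available for integrable chains, such as the harmonic one [RLL67], and for some integrable dynamics perturbed by noise in the bulk [BBO09, BG14]. For deterministic non-integrable systems, the closest work is that of Doyon [Do22]. Building on [Ma69, Pr14], he derives superdiffusion from assumptions on the clustering of dynamical correlations. We know of no published proof that avoids such assumptions. The difficulty is that the excess heat is carried by sound, and proving that sound propagates normally requires ergodic properties of the infinite chain.

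We show that no such information is needed when the particles move in the plane or in space and the chain is under tension. For every central potential satisfying a mild growth condition, we obtain three results.

1. Transverse equilibrium fluctuations of wavelength $n$ obey the linear wave equation for times $t\ll n^{3/2}$ (Theorem 3.1).
2. Start the chain with the linear temperature profile predicted by Fourier's law. In linear response, the current on the time scale $t$ exceeds the Fourier order by a factor $c\min\{t,N^2/t\}^{1/3}$. The Green–Kubo conductivity of the isolated chain diverges at least like $t^{1/3}$ (Theorem 4.1).
3. Steady states cannot be those of a normal conductor. In linear response, local equilibrium forces the conductivity to diverge (Theorem 4.1). At arbitrary temperatures, a regular profile and normal fluctuations force a current of at least $c(N\log N)^{-2/3}$ (Theorem 5.1).

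The first two results are unconditional. The third is an incompatibility statement: we do not exclude a steady state that carries a small current and has abnormal fluctuations or a rough profile. We do not claim that the exponent $1/3$ is optimal. Our divergence results do not cover pinned chains, zero tension, or $d=1$.

Testing the current against quadratic expressions in conserved fields is an idea taken from [LQSY04, Pr14, Do22]. Constraints imposed by rotation invariance on transverse modes are familiar in the physics of membranes, see e.g. [BKGM18]. The new ingredient is the explicit cubic correction in Proposition 3.4. It is a localized angular momentum, and it acts much like the div-curl lemma of Murat and Tartar.

## 2. Setup and Notations

### 2.1 Notations

Particles are labelled by $x\in\mathcal P=\{0,\dots,N\}$ and bonds by $y,z\in\mathcal B=\{\frac12,\dots,N-\frac12\}$. The letter $s$ denotes a label of either kind, and $b\in\{0,N\}$ an end of the chain. We put
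$$0^*=-\tfrac12,\qquad N^*=N+\tfrac12,\qquad \mathcal B^*=\mathcal B\cup\{0^*,N^*\},\qquad \epsilon_0=-1,\qquad \epsilon_N=1 .$$
We write $Df(s)=f(s+\frac12)-f(s-\frac12)$, and $D_1,D_2$ for functions of two labels. The first two coordinates of $\xi\in\mathbb R^d$ are $\xi^\parallel$ and $\xi^\perp$, and $\xi\wedge\xi'=\xi^\parallel\xi'^\perp-\xi^\perp\xi'^\parallel$.

The state consists of the momenta $p_x\in\mathbb R^d$ and the bond vectors $r_y=q_{y+1/2}-q_{y-1/2}\in\mathbb R^d$. The ends are pulled apart by the forces $\pm\tau e_1$, so that
$$H=\sum_x\frac{|p_x|^2}2+\sum_yU(r_y),\qquad U(r)=V(r)-\tau r^\parallel .$$
Let $\sigma_y=\nabla U(r_y)$ and $\sigma_{b^*}=0$. The Liouville operator $A$ is the vector field given by $Ar_y=Dp(y)$ and $Ap_x=D\sigma(x)$. With Langevin baths at temperatures $T_0,T_N>0$, the generator is
$$\mathcal L=A+\gamma\sum_b\bigl(T_b\Delta_b-p_b\cdot\nabla_b\bigr),\qquad\nabla_b=\nabla_{p_b}.$$
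We take $\gamma>0$ unless stated otherwise. For an $\mathbb R^d$-valued function $W$, we set $\nabla_b^*W=p_b\cdot W-T_b\nabla_b\cdot W$.

The total heat current is
$$J=AX=-\frac12\sum_y\sigma_y\cdot(p_{y-1/2}+p_{y+1/2}),\qquad X=\sum_xx\frac{|p_x|^2}2+\sum_yy\,U(r_y).$$
Since $\sigma=\nabla V-\tau e_1$, the convective part of the energy current has already been subtracted. That part causes the divergence found in [PC00], which is unrelated to heat conduction [BLR00].

### 2.2 Hypotheses

The following conditions are assumed throughout.

* *a.* $V$ is smooth, each of its derivatives is polynomially bounded, and $V(r)/|r|\to\infty$ as $|r|\to\infty$.
* *b.* $d\ge2$, $V$ depends only on $|r|$, and $\tau>0$.

Positive constants $c,C$ may depend on $d,V,\tau,\gamma$ and the temperatures. They never depend on $N$, on the time $t$, or on the length scale $n\in[1,N]$ used below.

*Equilibrium* means $T_0=T_N=T$. The Gibbs measure $\mu\propto e^{-H/T}$ is then invariant, and it is a product measure. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$. The formal adjoint $\mathcal L^\dagger$ is obtained by changing the sign of $A$. Under $\mu$ one has $\mathbf Er_y=\ell e_1$, and $\ell>0$ because $V$ is even in $r^\parallel$ and $\tau>0$. Integration by parts gives $\mathbf E\sigma_y=0$ and $\mathbf E\,\sigma_y\otimes r_y=T\,\mathrm{Id}$.

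Given positive numbers $\ell_y$, we write
$$\rho_y=r_y-\ell_ye_1 .$$
In equilibrium we always take $\ell_y=\ell$. A *field* is the $\parallel$ or $\perp$ component of $p$, $\rho$ or $\sigma$.

**Definition 2.1.** A *steady state* is an invariant probability measure with a smooth density and finite moments of all orders. Its current is $\mathcal J_N=\mathbf EJ/N$.

**Definition 2.2.** A *form of degree $k$ and size $a$* is a sum
$$\sum c(s_1,\dots,s_k)\,\theta^1_{s_1}\cdots\theta^k_{s_k},$$
where the $\theta^j$ are fields, $|c|\le Ca$, and $c$ vanishes unless all labels are within distance $Cn$ of each other. It is *localized* if all labels lie in one fixed interval of length $Cn$. We use the same words for a sum of boundedly many such expressions.

We collect three standard estimates. They are proved in Appendix A.

**Lemma 2.3.**

*a. Forms: In equilibrium, a form of degree $k$ and size $a$ has variance at most $Ca^2Nn^{k-1}$. If it is localized, its second moment is at most $Ca^2n^k$.*

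*b. Dissipation: In equilibrium, let $\gamma,\lambda\ge0$, and let $u\in L^2(\mu)$ solve $(\lambda-\mathcal L^\dagger)u=J$ in the sense of distributions. Then*
$$\lambda\|u\|^2+\gamma T\sum_b\|\nabla_bu\|^2\le\langle J,u\rangle .$$

*c. Entropy production: In a steady state, every smooth $W$ with polynomially bounded derivatives satisfies*
$$|\mathbf E\nabla_b^*W|^2\le\frac{T_b}\gamma\Bigl(\frac1{T_N}-\frac1{T_0}\Bigr)\mathcal J_N\;\mathbf E|W|^2 .$$

## 3. Transverse Sound

We first show that transverse waves propagate. Let $v=\pm\sqrt{\tau/\ell}$ and $\varphi\in C_0^\infty((-1,1))$, and define
$$Y(f)=\sum_xf(x)p_x^\perp-v\sum_yf(y)\rho_y^\perp,\qquad f_t(s)=n^{-1/2}\varphi\Bigl(\frac{s-s_0-vt}n\Bigr).$$
In equilibrium, $Y(f_0)$ has variance of order one. Let $Y_t$ be the value of $Y(f_t)$ at the state of the chain at time $t$.

**Theorem 3.1.** *Consider the stationary equilibrium process, with any $\gamma\ge0$. If $s_0$ and $s_0+vt$ belong to $[5n,N-5n]$, then*
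$$\mathbf E|Y_t-Y_0|^2\le C_\varphi\Bigl(\frac1n+\frac{t^2}{n^3}\Bigr).$$

The proof uses a few identities. They hold pointwise on phase space, for any choice of the $\ell_y$. Summation by parts gives
$$A\sum_xf(x)p_x=-\sum_yDf(y)\sigma_y,\qquad A\sum_yf(y)\rho_y=-\sum_xDf(x)p_x+\sum_b\epsilon_bf(b^*)p_b. \tag{3.1}$$
The force is central, so $r_y\wedge\nabla V(r_y)=0$. Inserting $r_y=\ell_ye_1+\rho_y$ and $\nabla V(r_y)=\tau e_1+\sigma_y$, we get
$$\ell_y\sigma_y^\perp=\tau\rho_y^\perp-\rho_y\wedge\sigma_y. \tag{3.2}$$
Thus the whole nonlinearity of the transverse force is $\rho\wedge\sigma$. We now show that this is nearly a time derivative.

Fix a smooth even function $g$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Define $\chi$ on the half-integers and $\eta$ on the integers by
$$\chi(s)=\tfrac12\operatorname{sgn}(s)\,g(s/n),\qquad D\chi(s)=\mathbf 1_{s=0}+\eta(s).$$
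Both $\chi$ and $n\eta$ are supported in $|s|\le2n$ and have total variation at most $C$. For $f$ defined on $\mathcal B^*$, put
$$\begin{aligned}\Omega(f)&=\sum_{z,x}f(z)\chi(x-z)\,\rho_z\wedge p_x,\\
\Theta(f)&=-\sum_{z,z'}f(z)\eta(z'-z)\,\rho_z\wedge\sigma_{z'}\\&\quad-\sum_{x',x}\Bigl(Df(x')\chi(x-x'-\tfrac12)-f(x'-\tfrac12)\eta(x-x')\Bigr)p_{x'}\wedge p_x .\end{aligned}$$

**Lemma 3.2.** *One has*
$$A\Omega(f)=-\sum_zf(z)\,\rho_z\wedge\sigma_z+\Theta(f)+\sum_b\epsilon_bf(b^*)\sum_x\chi(x-b^*)\,p_b\wedge p_x .$$

*Proof.* When $A$ acts on $p_x$, (3.1) gives $-\sum f(z)D\chi(z'-z)\rho_z\wedge\sigma_{z'}$. This is the first term of the claim plus the first term of $\Theta$.

When $A$ acts on $\rho_z$, we apply (3.1) to the function $z\mapsto f(z)\chi(x-z)$. Its difference at $x'$ is
$$Df(x')\chi(x-x'-\tfrac12)-f(x'-\tfrac12)D\chi(x-x').$$
Here $D\chi$ may be replaced by $\eta$, because $p_x\wedge p_x=0$. This gives the remaining terms. ∎

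*Proof of Theorem 3.1.* Let $\tilde Y=Y(f_t)+\ell^{-1}\Omega(Df_t)$. During the time interval considered, $\tilde Y$ involves no variable at the ends, so it is differentiable along trajectories. By (3.1) and (3.2),
$$AY(f_t)=vY(Df_t)+\ell^{-1}\sum_yDf_t(y)\,\rho_y\wedge\sigma_y .$$
Lemma 3.2 and $\partial_tf_t=-vf_t'$ then give
$$\frac{d\tilde Y}{dt}=vY(Df_t-f_t')-v\ell^{-1}\Omega(Df_t')+\ell^{-1}\Theta(Df_t).$$
The three terms are localized forms of degree at most two and size $n^{-5/2}$. By Lemma 2.3(a), their norms are at most $Cn^{-3/2}$. In the same way, $\|\Omega(Df_t)\|\le Cn^{-1/2}$. Integrating in time and using stationarity proves the claim. ∎

### 3.1 An almost conserved quantity

We next construct an observable that measures the energy flux carried by long transverse waves.

**Definition 3.3.** A pair of real kernels, $G$ on $\mathcal P\times\mathcal B^*$ and $K$ on $\mathcal B^*\times\mathcal B^*$, is *admissible* if $K$ and $D_2G$ are antisymmetric, $G(0,0^*)=1$, and
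$$D_1G(z,y)=\ell_zK(z,y)\qquad\text{for }z\in\mathcal B .$$

Antisymmetric kernels vanish on the diagonal. Hence an admissible pair satisfies $G(x,x\pm\frac12)=1$ for all $x$. To such a pair we associate
$$F=F_0+F_1,\qquad F_0=\sum_{x,y}G(x,y)p_x^\perp\rho_y^\perp,\qquad F_1=\sum_y\Omega(K(\cdot,y))\rho_y^\perp,$$
$$R=\sum_y\Theta(K(\cdot,y))\rho_y^\perp-\sum_x\Omega(D_2K(\cdot,x))p_x^\perp,\qquad \zeta_b=\epsilon_b\sum_zK(z,b^*)\chi(b-z)\rho_z^\parallel .$$
We also define vectors $Z_b^0,Z_b^1$ by requiring, for all $\xi\in\mathbb R^d$,
$$\begin{aligned}\xi\cdot Z_b^0&=\epsilon_b\,\xi^\perp\sum_xG(x,b^*)p_x^\perp,\\
\xi\cdot Z_b^1&=\epsilon_b\,\xi^\perp\Omega(K(\cdot,b^*))+\epsilon_b\sum_{x,y}K(b^*,y)\chi(x-b^*)(\xi\wedge p_x)\rho_y^\perp,\end{aligned}$$
and we set $W_b=Z_b^0+Z_b^1-\gamma\nabla_bF$.

**Proposition 3.4.** *For every admissible pair,*
$$\mathcal LF=T_N-T_0+\tilde R+\sum_b\nabla_b^*W_b,\qquad\text{where}\quad\tilde R=R+\sum_bT_b\zeta_b. \tag{3.3}$$

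*Proof.* By (3.1) and the antisymmetry of $D_2G$,
$$AF_0=-\sum_{z,y}\ell_zK(z,y)\sigma_z^\perp\rho_y^\perp+\sum_bp_b\cdot Z_b^0. \tag{3.4}$$
By (3.2) and the antisymmetry of $K$, the first term on the right equals $\sum K(z,y)(\rho_z\wedge\sigma_z)\rho_y^\perp$. On the other hand, Lemma 3.2 and (3.1) give
$$AF_1=-\sum_{z,y}K(z,y)(\rho_z\wedge\sigma_z)\rho_y^\perp+R+\sum_bp_b\cdot Z_b^1 .$$
The terms containing $\rho_z\wedge\sigma_z$ cancel. Since $F$ is linear in the momenta, we obtain $\mathcal LF=R+\sum_bp_b\cdot W_b$.

Finally, $\nabla_b\cdot Z_b^0=\epsilon_bG(b,b^*)=\epsilon_b$. The first term of $Z_b^1$ has divergence $\zeta_b$, while its second term and $\nabla_bF$ are divergence free. Hence $p_b\cdot W_b=\nabla_b^*W_b+T_b(\epsilon_b+\zeta_b)$. ∎

## 4. Linear Response

In this section $\mathcal L$ is the equilibrium generator. Lower the temperature of the right bath to $T-\delta$, and write the law of the chain as $(1+\delta h)\mu$. The Fokker–Planck equation, linearized in $\delta$, reads
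$$\partial_th=\mathcal L^\dagger h-\gamma T^{-2}(|p_N|^2-dT).$$
The local Gibbs state with a linear temperature profile corresponds to $h_0=-(X-\mathbf EX)/(NT^2)$, and we start from it. Since $\mathcal L^\dagger X=-J+\gamma N(dT-|p_N|^2)$, the function $w=NT^2(h-h_0)$ solves $\partial_tw=\mathcal L^\dagger w+J$. Its time average $u$, taken with the weight $t^{-1}e^{-t'/t}dt'$, solves
$$(\lambda-\mathcal L^\dagger)u=J,\qquad\lambda=1/t. \tag{4.1}$$
The mean current per bond on the time scale $t$ is therefore $\delta\,\kappa_N(t)/N$, where
$$\kappa_N(t)=\frac{\langle J,u\rangle}{NT^2}=\frac1{NT^2}\int_0^\infty e^{-t'/t}\,\mathbf E\bigl[J(t')J(0)\bigr]\,dt' .$$
This is the Green–Kubo formula. The value $t=\infty$ describes the steady state to first order in $\delta$. Statements for $t=\infty$ refer to any solution $u\in L^2(\mu)$ of (4.1) with $\lambda=0$, with $\kappa_N(\infty)=\langle J,u\rangle/(NT^2)$.

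Let $\mathcal H_1\subset L^2(\mu)$ be the closed span of the functions of a single $p_x$ or a single $r_y$. We measure correlations by
$$S_N(t)=\operatorname{dist}\bigl(u/(NT^2),\mathcal H_1\bigr)^2 .$$
To second order in $\delta$, the quantity $\delta^2S_N/2$ is the relative entropy of the state with respect to the product of its marginals. Local equilibrium in the sense of relative entropy thus requires $S_N=o(N)$.

**Theorem 4.1.** *For every $T>0$, there is $c>0$ such that the following holds for all $N$.*

*a. For $1\le t\le N^2$,*
$$\kappa_N(t)\ge c\,\min\{t,\;N^2/t\}^{1/3}.$$

*b. For $N\le t\le\infty$, one has $\kappa_N(t)\ge c$ and*
$$\kappa_N(t)^2\bigl(1+S_N(t)\bigr)\ge cN .$$

*c. For the isolated chain ($\gamma=0$) and every $t\ge1$, one has $\liminf_{N\to\infty}\kappa_N(t)\ge ct^{1/3}$.*

In particular, if the steady state is in local equilibrium, its conductivity diverges.

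*Proof.* We use the admissible pair
$$G(x,y)=g\bigl((x-y)/n\bigr),\qquad K=\ell^{-1}D_1G .$$

**Sizes.** We have $|K|\le C/n$ and $|D_1K|+|D_2K|\le C/n^2$. Thus $F_0$ has degree two and size $1$, $F_1$ has degree three and size $1/n$, and $R$ has degree three and size $1/n^2$.

The remaining forms are localized. The form $\zeta_b$ has degree one and size $1/n$. The vector $W_b$ has a part of degree one and size $1$, and a part of degree two and size $1/n$.

Both $F$ and $\tilde R$ are centred, the first by parity and the second by (3.3). Lemma 2.3(a) and $n\le N$ now yield
$$\|F\|^2\le CNn,\qquad\|\tilde R\|^2\le CN/n^2,\qquad\|W_b\|^2\le Cn. \tag{4.2}$$

**Overlap with the current.** Since $K(y,y)=0$, every monomial of $F_1$ contains centred variables from two different bonds. So $F_1$ is orthogonal to every function that depends only on the momenta and on one bond. In particular, $\langle J,F_1\rangle=0$. Using $G(y\pm\frac12,y)=1$, we find
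$$\langle J,F\rangle=\langle J,F_0\rangle=-NT^2 .$$

**The basic inequality.** We test (4.1) against $F$ and use (3.3). This gives
$$-NT^2=\lambda\langle u,F\rangle-T\sum_b\langle\nabla_bu,W_b\rangle-\langle u,\tilde R\rangle. \tag{4.3}$$
The integrations by parts are justified by a cutoff, since $u,\nabla_bu\in L^2(\mu)$ and all other functions involved are polynomially bounded. By Lemma 2.3(b), $\lambda\|u\|^2$ and $\|\nabla_bu\|^2$ are at most $CN\kappa$, where $\kappa=\kappa_N(t)$. With (4.2) we obtain
$$1\le C\kappa^{1/2}\Bigl(\frac nt+\frac nN\Bigr)^{1/2}+\frac CN|\langle u,\tilde R\rangle|. \tag{4.4}$$

**Proof of a.** We have $|\langle u,\tilde R\rangle|\le CN(\kappa t)^{1/2}/n$, so
$$\frac1\kappa\le C\Bigl(\frac nt+\frac nN+\frac t{n^2}\Bigr).$$
Take $n=t^{2/3}$ if $t\le N$, and $n=(Nt)^{1/3}$ if $N\le t\le N^2$.

**Proof of b.** The pair $G=1$, $K=0$ is also admissible. It has $\tilde R=0$ and satisfies (4.2) with $n=N$. So (4.4) gives $\kappa\ge c$ for $t\ge N$.

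We return to the previous pair and claim that $\tilde R\perp\mathcal H_1$. By (3.3) and (3.4),
$$\tilde R=-\ell\sum_{z\ne y}K(z,y)\sigma_z^\perp\rho_y^\perp+AF_1-\sum_b\nabla_b^*Z_b^1 .$$
Let $\phi$ be a smooth compactly supported function of a single $p_x$ or $r_y$. It is orthogonal to the first sum by independence. Next, $\langle\phi,AF_1\rangle=-\langle A\phi,F_1\rangle=0$, because each term of $A\phi$ involves only one bond. Finally, $\langle\nabla_b\phi,Z_b^1\rangle=0$, because $Z_b^1$ is linear in $\rho$ and $\nabla_b\phi$ depends only on $p_b$. This proves the claim.

It follows that $|\langle u,\tilde R\rangle|\le NT^2S_N^{1/2}\|\tilde R\|$. For $t\ge N$, (4.4) becomes
$$1\le C_1(\kappa n/N)^{1/2}+C_1(NS_N)^{1/2}/n$$
with some $C_1\ge1$. Put $n=2C_1(N(1+S_N))^{1/2}$. If $n\le N$, we get $\kappa\ge cN/n$, which is the assertion. If $n>N$, then $N\le4C_1^2(1+S_N)$, and the assertion follows from $\kappa\ge c$.

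**Proof of c.** For $\gamma=0$, we leave the boundary terms of (4.3) in the form $\langle u,\nabla_b^*W_b\rangle$. At fixed $n$ and $t$, the norm of $\nabla_b^*W_b$ is bounded in $N$, and $\|u\|\le t\|J\|\le CtN^{1/2}$. These terms are therefore $o(N)$. We get $1\le C\kappa^{1/2}(n/t+t/n^2)^{1/2}+o(1)$, and we choose $n=t^{2/3}$. ∎

## 5. Steady States Far from Equilibrium

We now fix arbitrary temperatures $T_0>T_N$, independent of $N$. In this section $\mathbf E$ and the $L^q$ norms $\|\cdot\|_q$ refer to a steady state.

**Definition 5.1.** A family of steady states, indexed by an unbounded set of lengths $N$, is *regular* if there are a constant $C_0$ and, for each $N$, numbers $\ell_y$ with the following properties.

* *Profile:* $C_0^{-1}\le\ell_y\le C_0$ and $\sum_y|\ell_{y+1}-\ell_y|\le C_0$.
* *Fluctuations:* for every field $\theta$ and all real coefficients $a_s$,
$$\Bigl\|\sum_sa_s\theta_s\Bigr\|_4\le C_0\Bigl(\sum_sa_s^2\Bigr)^{1/2}. \tag{5.1}$$

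Both properties belong to the usual description of a normal conductor. There, the mean bond length is a smooth function of a monotone temperature profile. Correlations are long-ranged but too weak to change the order of the fluctuations [Sp83].

**Theorem 5.2.** *For every regular family of steady states, there is $c>0$ such that, for all large $N$,*
$$\mathcal J_N\ge c\,(N\log N)^{-2/3}.$$
*In particular, no regular family satisfies Fourier's law $\mathcal J_N=O(1/N)$.*

*Proof.* Constants may now depend on $C_0$. Let $1\le M\le N^{1/3}$ be an integer, to be chosen later, and put $n=N/M$.

The sound speed varies along the chain, so we build the kernels from exact travelling waves. For $m=1,\dots,M$, let $\omega_m=m/N\le1/n$. Define $P_m$ on $\mathcal P$ and $Q_m$ on $\mathcal B^*$ recursively by
$$DQ_m(x)=\mathrm i\omega_mP_m(x),\qquad DP_m(y)=\mathrm i\omega_m\frac{\ell_y}\tau Q_m(y),\qquad P_m(0)=Q_m(0^*)=1. \tag{5.2}$$
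By (5.2), the pair
$$G(x,y)=\frac1M\sum_m\operatorname{Re}\bigl[P_m(x)\overline{Q_m(y)}\bigr],\qquad K(z,y)=\frac1{\tau M}\sum_m\operatorname{Re}\bigl[\mathrm i\omega_mQ_m(z)\overline{Q_m(y)}\bigr]$$
is admissible. Taking the expectation of (3.3) and using Lemma 2.3(c), we get
$$T_0-T_N\le|\mathbf E\tilde R|+C\mathcal J_N^{1/2}\sum_b\|W_b\|_2. \tag{5.3}$$
It remains to estimate $\tilde R$ and $W_b$ using only Definition 5.1.

**The waves are bounded.** We drop the index $m$ and put
$$\pi(x)=\operatorname{Re}\bigl[Q(x-\tfrac12)\overline{Q(x+\tfrac12)}\bigr]=\tfrac12\bigl(|Q(x-\tfrac12)|^2+|Q(x+\tfrac12)|^2-\omega^2|P(x)|^2\bigr).$$
By (5.2), the quantity $\tau|P(x)|^2+\ell_y\pi(x)$ takes the same value $\mathcal E_y$ at $x=y-\frac12$ and at $x=y+\frac12$. For $N$ large, $\omega$ is small, and this quantity is comparable to $|P(x)|^2+|Q(x-\frac12)|^2+|Q(x+\frac12)|^2$. Hence
$$\mathcal E_{y+1}\le(1+C|\ell_{y+1}-\ell_y|)\,\mathcal E_y .$$
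The profile has bounded variation, so $|P_m|+|Q_m|\le C$.

**The waves are almost orthogonal.** Consider the Gram matrix
$$\Gamma_{mm'}=\sum_xP_m\overline{P_{m'}}+\sum_y\frac{\ell_y}\tau Q_m\overline{Q_{m'}} .$$
Its diagonal entries are at most $CN$. Summation by parts in (5.2) gives
$$\mathrm i\,\frac{m-m'}N\,\Gamma_{mm'}=\sum_b\epsilon_b\Bigl(Q_m(b^*)\overline{P_{m'}(b)}+P_m(b)\overline{Q_{m'}(b^*)}\Bigr).$$
Hilbert's inequality states that the matrix with zero diagonal and off-diagonal entries $1/(m-m')$ has norm at most $\pi$. Therefore $\Gamma$ has norm at most $CN$. For $E_m=P_m$ or $E_m=Q_m$, we obtain the two mutually dual bounds
$$\sum_s\Bigl|\sum_mc_mE_m(s)\Bigr|^2\le CN\sum_m|c_m|^2,\qquad\sum_m\Bigl|\sum_sa_sE_m(s)\Bigr|^2\le CN\sum_s|a_s|^2. \tag{5.4}$$
The two labels $b^*$ may be included, since the waves are bounded and $M\le N$.

**Quadratic sums.** The expressions $\Omega$ and $\Theta$ are built from terms
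$$B_s=\theta_s\sum_{s'}k(s'-s)\theta'_{s'},$$
where $\theta,\theta'$ are fields and $k$ is one of $\chi$, $\chi(\cdot-\frac12)$, $n\eta$. We claim that, for every interval $I$ of length at most $n$,
$$\Bigl\|\sum_{s\in I}B_s\Bigr\|_2\le Cn\log n. \tag{5.5}$$

Only labels $s'$ in an interval $I'$ of length $Cn$ contribute. Since $k$ has bounded variation, it suffices to bound the sum of $\theta_s\theta'_{s'}$ over a set $\{(s,s')\in I\times I':s'-s\ge a\}$. Decompose the half-plane $s'-s\ge a$ into maximal dyadic squares. This splits the set into rectangles. For each $2^j\le Cn$, there are at most $Cn2^{-j}$ of them, with sides at most $2^j$. By (5.1) and Hölder's inequality, each contributes at most $C2^j$ in $L^2$. Summing over $j$ proves (5.5).

We deduce that, for $E_m(s)$ equal to $P_m(s)$, $Q_m(s)$ or $Q_m(s-\frac12)$,
$$\sum_m\Bigl\|\sum_sE_m(s)B_s\Bigr\|_2^2\le CN^2\log^2n. \tag{5.6}$$
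To see this, let $\beta_s=\sum_{s'\le s}(1-1/n)^{s-s'}B_{s'}$. Abel summation and (5.5) give $\|\beta_s\|_2\le Cn\log n$. If $\bar s$ is the last label, then
$$\sum_sE_m(s)B_s=E_m(\bar s)\beta_{\bar s}+\sum_{s<\bar s}\Bigl(\frac{E_m(s+1)}n-DE_m(s+\tfrac12)\Bigr)\beta_s .$$
We express $DE_m$ through (5.2) and apply the second bound in (5.4) pointwise on phase space. The sum over $m$ of the squared moduli is then at most
$$CM|\beta_{\bar s}|^2+CNn^{-2}\sum_s|\beta_s|^2 .$$
Taking expectations gives (5.6).

**The bulk term.** Insert $K$ into the definition of $R$. Then $R$ is the real part of boundedly many sums
$$\frac1M\sum_mc_m\Bigl(\sum_sE_m(s)B_s\Bigr)\Upsilon_m,\qquad|c_m|\le Cn^{-2},$$
where $\Upsilon_m$ is $\sum_y\overline{Q_m(y)}\rho_y^\perp$ or $\sum_x\overline{P_m(x)}p_x^\perp$. By (5.1), $\|\Upsilon_m\|_2\le CN^{1/2}$ and $\|\zeta_b\|_2\le Cn^{-1/2}$. The Cauchy–Schwarz inequality and (5.6) give
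$$|\mathbf E\tilde R|\le Cn^{-2}M^{-1/2}N^{3/2}\log n+Cn^{-1/2}\le CNn^{-3/2}\log n .$$

**The boundary terms.** The linear part of $W_b$ has coefficients $G(\cdot,b^*)$ and $G(b,\cdot)$. By the first bound in (5.4), their squares sum to at most $CN/M=Cn$. So this part has norm at most $Cn^{1/2}$.

By (5.6), the term $\Omega(K(\cdot,b^*))$ has norm at most $Cn^{-1}M^{-1/2}N\log n=CM^{1/2}\log n$.

The second term of $Z_b^1$ and the vector $\nabla_bF_1$ are averages over $m$ of products of two linear sums, with a prefactor $O(1/n)$. One sum has $O(n)$ terms and the other $O(N)$ terms, all with bounded coefficients. By (5.1), their norms are at most $Cn^{-1}(nN)^{1/2}=CM^{1/2}$.

Since $M\le n^{1/2}$, we conclude that $\|W_b\|_2\le Cn^{1/2}$.

**Conclusion.** Inequality (5.3) now reads
$$T_0-T_N\le CNn^{-3/2}\log N+C(n\mathcal J_N)^{1/2}.$$
Choose $M=\lfloor\varepsilon N^{1/3}(\log N)^{-2/3}\rfloor$. The first term on the right is at most $C\varepsilon^{3/2}$, which is less than $(T_0-T_N)/2$ for small $\varepsilon$. Hence $\mathcal J_N\ge c/n$, and the theorem follows. ∎

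## 6. Examples

### 6.1 Polynomial springs

Our hypotheses hold for the Fermi–Pasta–Ulam–Tsingou potential $V(r)=\frac12|r|^2+\frac\beta4|r|^4$ with any $\beta\ge0$. They also hold for the non-convex potential $V(r)=(|r|^2-1)^2$, which describes a spring with a rest length. Theorem 4.1 shows that these chains have infinite Green–Kubo conductivity at every temperature and every positive tension.

The harmonic case $\beta=0$ provides two checks. Its steady state is Gaussian, with covariance bounded by that of the Gibbs measure at temperature $T_0$. It is therefore regular, with $\ell_y=\tau$. Moreover, $\rho\wedge\sigma=0$, so the correction $F_1$ is unnecessary. Using $F_0$ with $n=1$ in (4.4) gives the ballistic bound $\kappa_N(t)\ge c\min\{t,N\}$. In particular, no matching upper bound in Theorem 4.1 can hold under our hypotheses alone.

### 6.2 Random springs

Disorder in the springs does not restore a finite conductivity. Draw the potential of each bond independently, with a common law, from a finite set of potentials satisfying *a* and *b*. Regard the type of a bond as an additional variable that does not evolve. Let $\mu$ be the joint law of the types and the corresponding Gibbs state, and define $\ell$ using this law.

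Then $\mu$ is again an invariant product measure, all fields are centred, and (3.2) holds. The proofs of Theorem 3.1 and of Theorem 4.1(a,c) use only these facts and the integration by parts formulas, which hold for each realization. Their conclusions therefore hold after averaging over the disorder.

## Appendix A. Proof of Lemma 2.3

**Proof of point *a*.** Under $\mu$, variables with different labels are independent. The fields are centred and have moments of all orders. So the covariance of two monomials vanishes unless they share a label and each of their $2k$ labels occurs at least twice. This leaves at most $k$ distinct labels, all within distance $Cn$ of each other, and hence at most $CNn^{k-1}$ terms.

For the second moment of a localized form, each label must again occur at least twice. This leaves at most $Cn^k$ terms.

**Proof of point *b*.** Let $\psi=g(H/a)$ with $a$ large. This function has compact support and satisfies $A\psi=0$ and $|\nabla_b\psi|^2\le C_N/a$.

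Let $u_\varepsilon$ be a mollification of $u$. The second-order part of $\mathcal L^\dagger$ has constant coefficients. Friedrichs' commutator lemma therefore shows that $(\lambda-\mathcal L^\dagger)u_\varepsilon\to J$ in $L^2_{\rm loc}$. Integration by parts gives
$$\langle\psi^2u_\varepsilon,(\lambda-\mathcal L^\dagger)u_\varepsilon\rangle=\lambda\|\psi u_\varepsilon\|^2+\gamma T\sum_b\bigl(\|\nabla_b(\psi u_\varepsilon)\|^2-\|u_\varepsilon\nabla_b\psi\|^2\bigr).$$
Let $\varepsilon\to0$ and then $a\to\infty$. The claim follows by weak lower semicontinuity.

**Proof of point *c*.** The Lebesgue density $f$ of the steady state solves
$$Af=\gamma\sum_b\nabla_b\cdot(T_b\nabla_bf+p_bf).$$
Let $0\le\vartheta\le1$ be smooth and compactly supported in $(0,\infty)$. Define $\Phi$ by $\Phi''(a)=\vartheta(a)/a$ and $\Phi(0)=\Phi'(0)=0$. Then $0\le\Phi(a)\le C_\vartheta a$ and $0\le a\Phi'(a)-\Phi(a)\le a$. Multiplying the equation by $\Phi'(f)$ gives
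$$\gamma^{-1}A\Phi(f)=\sum_b\Bigl(T_b\Delta_b\Phi(f)+\nabla_b\cdot(p_b\Phi(f))-T_b\vartheta(f)\frac{|\nabla_bf|^2}f+d\bigl(f\Phi'(f)-\Phi(f)\bigr)\Bigr).$$
Integrate against the cutoff $\psi$ from point *b*, and let it tend to $1$. The left side vanishes, and the first two terms on the right tend to zero by dominated convergence. Letting $\vartheta\uparrow1$, we find
$$\sum_bT_b\int\frac{|\nabla_bf|^2}f\le2d .$$
Expanding the square and using $\int p_b\cdot\nabla_bf=-d$, we obtain
$$\sum_b\frac1{T_b}\int\frac{|T_b\nabla_bf+p_bf|^2}f\le\sum_b\Bigl(\frac{\mathbf E|p_b|^2}{T_b}-d\Bigr). \tag{A.1}$$
The identities $\mathbf E\mathcal LX=\mathbf E\mathcal LH=0$ give
$$\mathcal J_N=\gamma(\mathbf E|p_N|^2-dT_N)=\gamma(dT_0-\mathbf E|p_0|^2).$$
So the right side of (A.1) equals $\gamma^{-1}(T_N^{-1}-T_0^{-1})\mathcal J_N$. Since $\mathbf E\nabla_b^*W=\int W\cdot(T_b\nabla_bf+p_bf)$, the claim follows from the Cauchy–Schwarz inequality. ∎

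## References

[BBO09] G. Basile, C. Bernardin, S. Olla. Thermal conductivity for a momentum conservative model. *Commun. Math. Phys.* 287 (2009).

[BCM19] R. Barreto, M. F. Carusela, A. G. Monastra. Non-linear fluctuating hydrodynamics with many conserved fields: the case of a 3D anharmonic chain. arXiv:1905.03024.

[BG14] C. Bernardin, P. Gonçalves. Anomalous fluctuations for a perturbed Hamiltonian system with exponential interactions. *Commun. Math. Phys.* 325 (2014).

[BKGM18] I. S. Burmistrov, V. Yu. Kachorovskii, I. V. Gornyi, A. D. Mirlin. Differential Poisson's ratio of a crystalline two-dimensional membrane. arXiv:1801.05053.

[BLR00] F. Bonetto, J. L. Lebowitz, L. Rey-Bellet. Fourier's law: a challenge to theorists. In *Mathematical Physics 2000*, Imperial College Press.

[Ca07] P. Carmona. Existence and uniqueness of an invariant measure for a chain of oscillators in contact with two heat baths. *Stochastic Process. Appl.* 117 (2007).

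[CEHR18] N. Cuneo, J.-P. Eckmann, M. Hairer, L. Rey-Bellet. Non-equilibrium steady states for networks of oscillators. *Electron. J. Probab.* 23 (2018).

[Do22] B. Doyon. Diffusion and superdiffusion from hydrodynamic projections. *J. Stat. Phys.* 186 (2022); arXiv:1912.01551.

[EH03] J.-P. Eckmann, M. Hairer. Spectral properties of hypoelliptic operators. *Commun. Math. Phys.* 235 (2003).

[EPR99a] J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. *Commun. Math. Phys.* 201 (1999).

[EPR99b] J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet. Entropy production in nonlinear, thermally driven Hamiltonian systems. *J. Stat. Phys.* 95 (1999).

[LLP97] S. Lepri, R. Livi, A. Politi. Heat conduction in chains of nonlinear oscillators. *Phys. Rev. Lett.* 78 (1997).

[LLP26] S. Lepri, R. Livi, A. Politi. Anomalous transport in the Fermi–Pasta–Ulam–Tsingou model: a review and open problems. arXiv:2602.15512.

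[LQSY04] C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. *Commun. Math. Phys.* 244 (2004).

[Ma69] P. Mazur. Non-ergodicity of phase functions in certain systems. *Physica* 43 (1969).

[NR02] O. Narayan, S. Ramaswamy. Anomalous heat conduction in one-dimensional momentum-conserving systems. *Phys. Rev. Lett.* 89 (2002).

[PC00] T. Prosen, D. K. Campbell. Momentum conservation implies anomalous energy transport in 1D classical lattices. *Phys. Rev. Lett.* 84 (2000).

[Pr14] T. Prosen. Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators. *Phys. Rev. E* 89 (2014).

[RLL67] Z. Rieder, J. L. Lebowitz, E. Lieb. Properties of a harmonic crystal in a stationary nonequilibrium state. *J. Math. Phys.* 8 (1967).

[RT02] L. Rey-Bellet, L. E. Thomas. Exponential convergence to non-equilibrium stationary states in classical statistical mechanics. *Commun. Math. Phys.* 225 (2002).

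[Sp83] H. Spohn. Long range correlations for stochastic lattice gases in a non-equilibrium steady state. *J. Phys. A* 16 (1983).

[Sp14] H. Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. *J. Stat. Phys.* 154 (2014).

[WL04] J.-S. Wang, B. Li. Intriguing heat conduction of a chain with transverse motions. *Phys. Rev. Lett.* 92 (2004).
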